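\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Algorithm}[Theorem]{Algorithm}
\newtheorem{Remark}[Theorem]{Remark}
\def\R{\mathbb{R}}\def\ph{\varphi}\def\ox{\bar x}\def\op{\bar\varphi}
\def\ve{\varepsilon}\def\la{\langle}\def\ra{\rangle}

\begin{document}
\begin{center}
{\bf\Large A Superlinearly Convergent Black-Box Newton Method\\[0.5ex] for Nonsmooth Minimization}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}. This paper addresses a long-standing question of nonsmooth optimization: can one converge superlinearly, with every oracle call counted, when the oracle returns only a function value and one subgradient? We give a positive answer in the standard $\mathcal{VU}$ setting, that is, at nondegenerate minimizers of partly smooth functions with quadratic growth. The proposed Newton-type algorithm fits an approximate Euler identity to the data collected so far. Each iteration makes one oracle call and solves one semidefinite program. The algorithm uses neither the optimal value, nor the active manifold, nor proximal or second-order information. For subanalytic functions in this setting, it reaches accuracy $\ve$ locally within $O(n^2\log\log(1/\ve))$ calls. The analysis also covers almost all linear perturbations of any definable convex function, a class of convex functions with higher-order growth, and, with polynomial models, composite functions without strict complementarity. For convex functions we obtain a globally convergent version whose only input is a starting point.}

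\section{Introduction and Overview}

Let $\ph\colon\R^n\to\R$ be ${\cal C}^2$-smooth around a minimizer $\ox$ at which its Hessian is positive-definite. The {\em classical Newton method} for finding $\ox$ comes from the approximate identity
\begin{equation}\label{classical}
\nabla\ph(x)=\nabla^2\ph(x)(x-\ox)+o(\|x-\ox\|),
\end{equation}
which is linear in the unknown point. One drops the remainder and solves for $\ox$. The convergence is superlinear because the remainder is small and the Hessian is invertible.

Khanh, Mordukhovich and Phat \cite{KMP} showed how little smoothness this argument needs. They replace the Hessian by the second-order subdifferential. Then \eqref{classical} becomes the {\em semismooth$^*$ property} of Gfrerer and Outrata \cite{GO}, and invertibility becomes metric regularity. For prox-regular functions they apply the scheme to the Moreau envelope, which converts linear growth across the kinks of $\ph$ into quadratic growth. Their algorithms, like the recent ones in \cite{KLM,NVV,Roubal}, need access to the structure of the problem, such as a proximal mapping or a generalized derivative of the subgradient mapping.

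Here we consider the {\em black-box} setting. An oracle returns, for a given $x$, the value $\ph(x)$ and one subgradient $v\in\partial\ph(x)$, over whose choice we have no control. Put $\op:=\ph(\ox)$, and let $N(\ve)$ be the number of calls made until a point with $\ph(x)\le\op+\ve$ is evaluated. A method is {\em superlinearly convergent} if
\begin{equation}\label{goal}
N(\ve)=o\big(\log(1/\ve)\big)\quad\mbox{as }\;\ve\downarrow0.
\end{equation}
Equivalently, the $k$th root of the best objective gap after $k$ calls tends to zero. Cutting-plane methods give $N(\ve)=O(n\log(1/\ve))$, and this order is optimal over all Lipschitzian convex functions \cite{NY}. So \eqref{goal} requires some structure. The accepted one is the $\mathcal{VU}$ structure \cite{LOS}, or {\em partial smoothness} \cite{Lewis,Hare}: the function is smooth along a manifold through $\ox$ and sharp across it. The question is {\em whether a black-box method can achieve \eqref{goal} for such functions without being told their structure}. The search for superlinear black-box methods goes back to Lemar\'echal's work of the 1970s; see Mifflin and Sagastiz\'abal \cite{MS12} for the history and Lewis and Wylie \cite{LW} for a later account.

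The closest results known to us are the following. Lemar\'echal and Mifflin \cite{LM} obtained superlinear convergence for $n=1$. The $\mathcal{VU}$-algorithm of Mifflin and Sagastiz\'abal \cite{MS05} has, under suitable assumptions, superlinearly convergent serious steps, but the null steps between them are not counted. The bundle Newton method of Lewis and Wylie \cite{LW} converges quadratically for finite maxima of smooth functions, given Hessians and the number of active pieces. With first-order information, Han and Lewis \cite{HL} obtained linear convergence for such maxima, and Davis and Jiang \cite{DJ} obtained nearly linear convergence, with dimension-free constants, for generic definable functions. Charisopoulos and Davis \cite{CD} achieved \eqref{goal} for semismooth functions with {\em sharp} growth and a {\em known} optimal value. Sharp growth excludes the quadratic valleys of the $\mathcal{VU}$ setting.

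As in the classical Newton method and in \cite{KMP}, we find an identity that is linear in the unknowns and has a small remainder, and take the next iterate from it. Whereas the Moreau envelope equalizes the orders of growth, we make these orders part of the unknowns. Our replacement for \eqref{classical} is the {\em Euler identity}
\begin{equation}\label{euler}
\ph(x)-\op=\la v,\bar B(x-\ox)\ra+o\big(\ph(x)-\op\big),\qquad v\in\partial\ph(x).
\end{equation}
In the $\mathcal{VU}$ setting, the matrix $\bar B$ equals $1/2$ along the manifold and $1$ across it. Each oracle call gives one approximate linear equation for the triple $(\bar B,\bar B\ox,\op)$. Among the triples that fit these equations we select one with the lowest optimal value, and we call the oracle at the minimizer it predicts. The results are as follows.

\begin{itemize}
\item Under \eqref{euler}, or a polynomial version of it, this method converges locally and superlinearly. If the remainder is of higher order, then $N(\ve)=O(\log\log(1/\ve))$; see Theorem~\ref{local}.
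\item For convex functions, a single algorithm without parameters has these rates from every starting point; see Theorem~\ref{global} and Corollary~\ref{universal}.
\item Identity \eqref{euler} holds in the $\mathcal{VU}$ setting, which answers the above question; see Theorem~\ref{VU} and Corollary~\ref{answer}. Theorems~\ref{tame} and \ref{composite} treat further classes.
\end{itemize}

Several ingredients have predecessors. Jacobson and Oksman \cite{JO} fitted \eqref{euler} with a scalar $\bar B$ to minimize smooth functions. Choosing the lowest consistent value is the rule of Kelley's method \cite{Kelley}. Our counting argument is related to the linear independence argument of \cite{CD} and to the eluder dimension of Russo and Van Roy \cite{RV}.

Section~\ref{prel} collects the background. Section~\ref{models} introduces Euler semismoothness and gives a criterion for it. Section~\ref{newton} contains the algorithm and its local analysis, and Section~\ref{glob} contains the globalization. Section~\ref{appl} verifies the assumptions for the main classes of functions. Section~\ref{conc} states what remains open.

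\section{Variational Analysis: Preliminaries and Discussions}\label{prel}

Throughout the paper, $\ph$ is locally Lipschitzian and $\partial\ph$ is its limiting subdifferential \cite{RW}. The mapping $\partial\ph$ is locally bounded and outer semicontinuous. We call $\ph$ {\em weakly convex} around $\ox$ if $\ph+\frac\rho2\|\cdot\|^2$ is convex on a ball centered at $\ox$ for some $\rho\ge0$. In the interior of that ball,
\begin{equation}\label{wc}
\ph(x')\ge\ph(x)+\la v,x'-x\ra-\tfrac\rho2\|x'-x\|^2\quad\mbox{for all }\;v\in\partial\ph(x).
\end{equation}
For a symmetric matrix $B$ and $t>0$ we write $t^B:=\exp(B\log t)$. The next notion is due to Lewis \cite{Lewis}.

\begin{Definition}[\bf partial smoothness]\label{ps}
A function $\ph$ that is weakly convex around $\ox$ is {\sc partly smooth} at $\ox$ relative to a ${\cal C}^2$-manifold $M\ni\ox$ if the following hold:\\[0.5ex]
{\bf(i)} The restriction of $\ph$ to $M$ is ${\cal C}^2$-smooth around $\ox$.\\
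{\bf(ii)} The affine hull of $\partial\ph(\ox)$ is parallel to the normal space of $M$ at $\ox$.\\
{\bf(iii)} The mapping $\partial\ph$ is continuous at $\ox$ relative to $M$.
\end{Definition}

We use the following facts about functions {\em definable} in an o-minimal structure on the real field; see \cite{DM,Miller}.\\[1ex]
{\bf(O1)} A bounded definable function on $(0,1)$ has a limit at $0$.\\[0.5ex]
{\bf(O2)} A definable function on an open set is ${\cal C}^3$-smooth outside a relatively closed null set. The boundary of a definable set is a null set.\\[0.5ex]
{\bf(O3)} If the structure is {\em polynomially bounded}, a definable function $\psi\ge0$ either vanishes for all small $s>0$ or satisfies $\psi(s)=cs^\mu(1+o(1))$ as $s\downarrow0$ with $c>0$. In the latter case the power function $s^\mu$ is definable.\\[1ex]
Semialgebraic and globally subanalytic functions are definable in polynomially bounded structures.

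The last preliminary result is a standard consequence of Brunn's theorem.

\begin{Lemma}[\bf volume of a slab]\label{slab}
Let $P=-P\subset\R^D$, $D\ge2$, be a convex body. Let $L$ be a linear functional with $\max_PL\ge h>0$. Then for every $\delta>0$ we have
$${\rm vol}\big(P\cap\{|L|\le\delta\}\big)\le(D\delta/h)\,{\rm vol}\,P.$$
\end{Lemma}
\begin{proof}
Let $q$ be the density of the image under $L$ of Lebesgue measure on $P$. It is even, and $q^{1/(D-1)}$ is concave on its support by Brunn's theorem \cite{Schneider}. Hence $q\le q(0)$, and $q(t)\ge q(0)(1-|t|/h)^{D-1}$ for $|t|<h$. Thus the slab has volume at most $2\delta q(0)$, while ${\rm vol}\,P\ge2hq(0)/D$.
\end{proof}

\section{Newton Models and Euler Semismoothness}\label{models}

We first describe the identities that the algorithm fits to the data.

\begin{Definition}[\bf Newton models]
A {\sc Newton model} is a triple $w=(a,\ell,m)$ consisting of an {\em apex} $a\in\R^n$, a {\em level} $\ell\in\R$, and a function
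$$m(x,v)=\ell+\pi(x)+\la v,Z(x)\ra,$$
where $\pi\colon\R^n\to\R$ and $Z\colon\R^n\to\R^n$ are polynomials vanishing at $a$. The model is {\sc linear} if $\pi=0$ and $Z(x)=B(x-a)$ with a symmetric matrix $0\prec B\preceq I$.
\end{Definition}

A model predicts the value at its apex whichever subgradient the oracle returns:
\begin{equation}\label{apex}
m(a,v)=\ell\quad\mbox{for all }\;v\in\R^n.
\end{equation}

\begin{Definition}[\bf Euler semismoothness]\label{es}
A function $\ph$ is {\sc Euler semismooth} at a strict local minimizer $\ox$ if there is a Newton model $\bar w=(\ox,\op,\bar m)$ such that
\begin{equation}\label{ES}
\sup_{v\in\partial\ph(x)}|\ph(x)-\bar m(x,v)|=o\big(\ph(x)-\op\big)\quad\mbox{as }\;x\to\ox.
\end{equation}
It is so {\sc of order} $\alpha>0$ if the right-hand side can be replaced by $O((\ph(x)-\op)^{1+\alpha})$. We add the word {\sc linearly} if $\bar w$ can be chosen linear, and then denote its matrix by $\bar B$.
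\end{Definition}

The two scalar cases $\bar B=I$ and $\bar B=\frac12I$ contain familiar assumptions. Part (ii) below applies, in particular, to the tilt-stable minimizers treated in \cite[Section~5]{KMP}.

\begin{Proposition}[\bf relationships with semismoothness]\label{rel}
The function $\ph$ is linearly Euler semismooth at $\ox$ in each of the following cases, where $\kappa>0$.\\[0.5ex]
{\bf(i)} Near $\ox$ we have $\ph(x)-\op\ge\kappa\|x-\ox\|$, and $\ph(x)-\op-\la v,x-\ox\ra=o(\|x-\ox\|)$ uniformly in $v\in\partial\ph(x)$.\\[0.5ex]
{\bf(ii)} Near $\ox$ we have $\ph(x)-\op\ge\kappa\|x-\ox\|^2$, the function $\ph$ is of class ${\cal C}^{1,1}$, and $\nabla\ph$ is semismooth$^*$ at $\ox$.
\end{Proposition}
\begin{proof}
Case (i) is immediate with $\bar B=I$. In case (ii) we have $\nabla\ph(\ox)=0$. By \cite[Lemma~5.5]{KMP}, the semismooth$^*$ property means that
$$\|\nabla\ph(x)-z\|=o(\|x-\ox\|)\quad\mbox{uniformly in }\;z\in\partial^2\ph(x)(x-\ox),$$
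where $\partial^2\ph(x)(h)=\partial\la h,\nabla\ph\ra(x)$. The estimate passes to the convex hull of this set.

For a unit vector $h$ put $p(s):=\la\nabla\ph(\ox+sh),h\ra$. Clarke's chain rule \cite{Clarke} shows that for almost all small $s$ we have $p'(s)=\la z,h\ra$ with some $z\in{\rm co}\,\partial^2\ph(\ox+sh)(h)$. Hence $sp'(s)-p(s)=o(s)$ uniformly in $h$. Integration gives $sp(s)-2(\ph(\ox+sh)-\op)=o(s^2)$. In view of the growth condition, this is \eqref{euler} with $\bar B=\frac12I$.
\end{proof}

The main result of this section derives \eqref{euler} from the behavior of function values alone.

\begin{Theorem}[\bf scaling criterion]\label{scaling}
Let $B$ be symmetric with $\lambda I\preceq B\preceq I$ for some $\lambda>0$. Assume that $\ph$ is convex around $\ox$, or that $\ph$ is weakly convex around $\ox$ and $\lambda\ge\frac12$. Suppose that the functions
\begin{equation}\label{blow}
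\ph_t(y):=\frac{\ph(\ox+t^By)-\op}{t}
\end{equation}
converge as $t\downarrow0$, uniformly on bounded sets, to a finite function $\ph_0$ that is positive off the origin. Then the following hold:\\[0.5ex]
{\bf(i)} There is $\kappa>0$ with $\ph(x)-\op\ge\kappa\|x-\ox\|^{1/\lambda}$ near $\ox$, and $\ph$ is linearly Euler semismooth at $\ox$ with $\bar B=B$.\\[0.5ex]
{\bf(ii)} If $\ph$ near $\ox$ and $t\mapsto t^B$ are definable in one polynomially bounded structure, then the Euler semismoothness is of positive order.
\end{Theorem}
\begin{proof}
Put $\delta(t):=\sup_{\|y\|\le2}|\ph_t(y)-\ph_0(y)|$. The function $\ph_0$ is continuous. Passing to the limit in $\ph_t(s^By)=s\ph_{st}(y)$ gives
\begin{equation}\label{hom}
\ph_0(s^By)=s\ph_0(y)\quad\mbox{for all }\;s>0.
\end{equation}
Every $x\ne\ox$ close to $\ox$ can be written as $x=\ox+t^By$ with $\|y\|=1$ and $t\le\|x-\ox\|\le t^\lambda$. Since $\ph_0$ lies between two positive constants on the unit sphere, there are $c_1,c_2>0$ such that
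\begin{equation}\label{comp}
c_1t\le\ph(x)-\op\le c_2t
\end{equation}
for all such $x$. This proves the growth estimate.

Take $v\in\partial\ph(x)$ and put $\eta:=t^{-1}t^Bv$. Either $\rho=0$ in \eqref{wc}, or $\|t^B\|^2\le t$. In both cases, for small $t$,
\begin{equation}\label{sub}
\ph_t(y')\ge\ph_t(y)+\la\eta,y'-y\ra-\tfrac\rho2\|y'-y\|^2\quad\mbox{whenever }\;\|y'\|\le2.
\end{equation}
Letting $y'-y$ range over the unit ball shows that $\|\eta\|$ is bounded independently of $x$ and $v$.

Now take $y'=e^{\sigma B}y$ with $|\sigma|\le\frac12$. Then $\|y'\|\le2$ and $\|y'-y-\sigma By\|\le\sigma^2$. Moreover, $\ph_0(y')=e^\sigma\ph_0(y)$ by \eqref{hom}. Thus \eqref{sub} yields
$$\sigma\la\eta,By\ra\le\sigma\ph_0(y)+2\delta(t)+C\sigma^2$$
with a constant $C$. Using both signs of $\sigma$ and optimizing over $|\sigma|$, we get $|\la\eta,By\ra-\ph_0(y)|=O(\sqrt{\delta(t)})$. Therefore
$$\big|\la v,B(x-\ox)\ra-(\ph(x)-\op)\big|=t\,\big|\la\eta,By\ra-\ph_t(y)\big|=O\big(t\sqrt{\delta(t)}\big).$$
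Together with \eqref{comp}, this proves (i).

In case (ii), the function $\delta$ is definable for small $t$ and tends to zero. By (O3) we have $\delta(t)=O(t^{2\alpha})$ for some $\alpha>0$. The last estimate and \eqref{comp} then give the order $\alpha$.
\end{proof}

\begin{Example}[\bf scope of Euler semismoothness]\label{scope}
The convex function $\ph(x):=2x_1^2+|x_2-x_1^2|$ satisfies \eqref{euler} at the origin with $\bar B={\rm diag}(\frac12,1)$ and zero remainder. No scalar matrix works. The axis $x_1=0$ would require the scalar $1$, while the subgradient $(4x_1,0)$ on the parabola $x_2=x_1^2$ would require $\frac12$.

On the other hand, let $\ph(x):=x^{3/2}$ for $x\ge0$ and $\ph(x):=|x|^{5/2}$ for $x<0$. Condition \eqref{ES} for $x<0$ forces $Z'(0)=\frac25$ and $\pi(x)=O(|x|^3)$, and then it fails for $x>0$. So a semialgebraic convex function need not be Euler semismooth.
\end{Example}

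\section{Generalized Newton Method with a First-Order Oracle}\label{newton}

A {\em model class} is a compact set $\mathcal W$ of Newton models whose functions $m$ lie in a linear space of dimension $D\ge2$. We use two classes. Both depend on a center $c\in\R^n$ and a radius $r>0$, and in both the levels range over $[\ph(c)-1,\ph(c)]$.

\begin{itemize}
\item The class $\mathcal A(c,r,\lambda)$ consists of the linear models with $\lambda I\preceq B\preceq I$ and $\|B(a-c)\|\le r$. Here $D=(n+1)(n+2)/2$, and the apexes lie within $r/\lambda$ of $c$.
\item The class $\mathcal P(c,r,j)$ consists of the models with $\|a-c\|\le r$ for which $\pi$ and $Z$ have degree at most $j$, and their coefficients in powers of $x-a$ lie in $[-j,j]$. Here $D=(n+1)\binom{n+j}{j}$.
\end{itemize}

A {\em tolerance} is a nondecreasing function $\theta\colon[0,\infty)\to[0,1/(8D)]$ that is positive on $(0,\infty)$. We put $\theta(\infty):=\sup\theta$.

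\begin{Algorithm}[\bf black-box Newton-type algorithm]\label{alg}
Fix a model class $\mathcal W$ and a tolerance $\theta$.\\[1ex]
{\bf Step~0:} Set $W_0:=\mathcal W$ and $k:=1$.\\[0.5ex]
{\bf Step~1:} If $W_{k-1}=\emptyset$, stop with failure. Otherwise choose a model $w_k=(a_k,\ell_k,m_k)$ of lowest level in $W_{k-1}$.\\[0.5ex]
{\bf Step~2:} Call the oracle at $x^k:=a_k$ to get $\ph(x^k)$ and $v^k\in\partial\ph(x^k)$. Put $s_k:=\ph(x^k)-\ell_k$. If $s_k<0$, stop with failure.\\[0.5ex]
{\bf Step~3:} Keep the models that explain the new data:
\begin{equation}\label{cut}
W_k:=\big\{(a,\ell,m)\in W_{k-1}\;\big|\;|m(x^k,v^k)-\ph(x^k)|\le\theta(s_k)\big(\ph(x^k)-\ell\big)\big\}.
\end{equation}
{\bf Step~4:} Replace $k$ by $k+1$ and return to Step~1.
\end{Algorithm}

For the class $\mathcal A(c,r,\lambda)$, put $b:=B(a-c)$. Then Step~1 is the {\em semidefinite program}
\begin{equation}\label{sdp}
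\begin{array}{ll}
\mbox{minimize}&\ell\\[0.5ex]
\mbox{subject to}&\big|\la v^i,B(x^i-c)-b\ra+\ell-\ph(x^i)\big|\le\theta(s_i)\big(\ph(x^i)-\ell\big),\quad i<k,\\[0.5ex]
&\lambda I\preceq B\preceq I,\quad\|b\|\le r,\quad\ph(c)-1\le\ell\le\ph(c)
\end{array}
\end{equation}
in the variables $(B,b,\ell)$, and the new iterate is $x^k=c+B_k^{-1}b_k$. For $\mathcal P(c,r,j)$, Step~1 is a nonconvex polynomial program. We assume that the subproblems are solved exactly.

The next lemma is the core of the analysis. It requires nothing of $\ph$ beyond local Lipschitz continuity. Denote
$$K(\ve):=\#\{k\mid s_k>\ve\}.$$

\begin{Lemma}[\bf counting the iterations]\label{count}
Suppose that Algorithm~{\rm\ref{alg}} never fails. Then there is $\Gamma>0$ such that for all $0<\sigma<\tau\le\infty$,
\begin{equation}\label{range}
\#\{k\mid\sigma<s_k\le\tau\}\le D\,\frac{\log\max\{1,\Gamma/(\theta(\tau)\sigma)\}}{\log\big(1/(4D\theta(\tau))\big)}.
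\end{equation}
Consequently, the following hold:\\[0.5ex]
{\bf(i)} We have
$$\limsup_{\ve\downarrow0}\frac{K(\ve)}{\log(1/\ve)}\le\frac{D}{\log\big(1/(4D\theta(0+))\big)},$$
where the right-hand side is zero if $\theta(0+)=0$.\\[0.5ex]
{\bf(ii)} If $\theta(s)=\min\{1/(8D),s^\alpha\}$ with $\alpha\in(0,1]$, then there is a constant $C$ such that, for all small $\ve$,
$$K(\ve)\le C+\frac{4D}{\alpha}\log_2\log(1/\ve).$$
\end{Lemma}
\begin{proof}
Fix a Euclidean norm on the $D$-dimensional space $E$ that contains the functions $m$. Let $R>0$ bound the distances between the functions of the class. Define the linear functionals $L_k(e):=e(x^k,v^k)$ on $E$. The apexes lie in a compact set and $\partial\ph$ is locally bounded, so $\|L_k\|\le G$ for some constant $G>0$.

The sets $W_k$ are nested, nonempty and compact. Pick a model in their intersection, let $m_*$ be its function, and put $e_k:=m_k-m_*$. Then $\|e_k\|\le R$.

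Every model in $W_i$ has level at least $\ell_i$. By \eqref{cut}, its function $m$ therefore satisfies $|L_i(m)-\ph(x^i)|\le\theta(s_i)s_i$. This applies to $m_*$, and to $m_k$ whenever $k>i$. On the other hand, \eqref{apex} gives $L_k(m_k)-\ph(x^k)=-s_k$. Since $\theta\le\frac12$, we obtain
\begin{equation}\label{tri}
|L_i(e_k)|\le2\theta(s_i)s_i\;\;\mbox{ for }\;i<k,\qquad|L_k(e_k)|\ge s_k/2.
\end{equation}

Let $k_1<\dots<k_p$ be indices with $\sigma<s_{k_i}\le\tau$. Let $P_0$ be the ball of radius $R$ centered at the origin of $E$, and define
$$P_i:=P_{i-1}\cap\{e\mid|L_{k_i}(e)|\le2\theta(\tau)s_{k_i}\},\qquad i=1,\dots,p.$$
These are symmetric convex bodies. The first inequality in \eqref{tri} shows that $e_{k_i}\in P_{i-1}$. The second one and Lemma~\ref{slab} then give
$${\rm vol}\,P_i\le4D\theta(\tau)\,{\rm vol}\,P_{i-1}.$$
But $P_p$ contains the ball of radius $\min\{R,2\theta(\tau)\sigma/G\}$ centered at the origin. Hence
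$$\big(4D\theta(\tau)\big)^p\ge\min\big\{1,2\theta(\tau)\sigma/(GR)\big\}^D.$$
Since $4D\theta(\tau)\le\frac12$, this is \eqref{range} with $\Gamma:=GR/2$.

Taking $\tau=\infty$ in \eqref{range} shows that $K(\sigma)$ is finite for every $\sigma>0$. To prove (i), bound $K(\ve)-K(\tau)$ by \eqref{range}. Divide by $\log(1/\ve)$, let $\ve\downarrow0$, and then let $\tau\downarrow0$.

To prove (ii), take $\sigma=\tau^2$. As $\tau\downarrow0$, the right-hand side of \eqref{range} tends to $D(2+\alpha)/\alpha<4D/\alpha$. So there is $\tau_0\in(0,e^{-1})$ such that each interval $(\tau^2,\tau]$ with $\tau\le\tau_0$ contains $s_k$ for at most $4D/\alpha$ indices $k$. The interval $(\ve,\tau_0]$ is covered by at most $1+\log_2\log(1/\ve)$ such intervals, and (ii) follows.
\end{proof}

It remains to ensure that the algorithm does not fail and that $s_k$ bounds the objective gap. Given a model $\bar w=(\ox,\op,\bar m)$, we impose two assumptions.\\[1ex]
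{\bf(H1)} The model $\bar w$ belongs to $\mathcal W$.\\[0.5ex]
{\bf(H2)} Every apex $x$ of a model in $\mathcal W$ satisfies $\ph(x)\ge\op$ and
$$|\ph(x)-\bar m(x,v)|\le\theta\big(\ph(x)-\op\big)\big(\ph(x)-\op\big)\quad\mbox{for all }\;v\in\partial\ph(x).$$

\begin{Lemma}[\bf well-posedness]\label{well}
Under {\rm(H1)} and {\rm(H2)}, Algorithm~{\rm\ref{alg}} never fails. Moreover, $\ell_k\le\op$ and $0\le\ph(x^k)-\op\le s_k$ for all $k$.
\end{Lemma}
\begin{proof}
We have $\bar w\in W_0$. If $\bar w\in W_{k-1}$, then Step~1 gives $\ell_k\le\op$, and hence $s_k\ge\ph(x^k)-\op\ge0$. Since $\theta$ is nondecreasing, (H2) shows that $\bar w$ satisfies the inequality in \eqref{cut}. Thus $\bar w\in W_k$, and induction completes the proof.
\end{proof}

We can now state the main local result. It does not require convexity.

\begin{Theorem}[\bf local superlinear convergence]\label{local}
Let $\ph$ be Euler semismooth at $\ox$ with the model $\bar w$. Take $\mathcal W=\mathcal P(c,r,j)$, where $j$ bounds the degrees and coefficients of $\bar w$. In the linear case one may instead take $\mathcal W=\mathcal A(c,r,\lambda)$ with $\lambda I\preceq\bar B$. For each tolerance below there is $r_0>0$ such that, whenever $\|c-\ox\|\le r\le r_0$, assumptions {\rm(H1)} and {\rm(H2)} hold and Algorithm~{\rm\ref{alg}} has the stated rate.\\[0.5ex]
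{\bf(i)} For any tolerance with $\theta(0+)>0$,
$$\limsup_{\ve\downarrow0}\frac{N(\ve)}{\log(1/\ve)}\le\frac{D}{\log\big(1/(4D\theta(0+))\big)}.$$
{\bf(ii)} There is a tolerance with $\theta(0+)=0$ for which $N(\ve)=o(\log(1/\ve))$.\\[0.5ex]
{\bf(iii)} Suppose that $\bar w$ has order $\alpha_0$. For $\theta(s)=\min\{1/(8D),s^\alpha\}$ with $0<\alpha<\alpha_0$ and $\alpha\le1$, there is a constant $C$ such that, for all small $\ve$,
$$N(\ve)\le C+\frac{4D}{\alpha}\log_2\log(1/\ve).$$
For the class $\mathcal A$, the coefficient of $\log_2\log(1/\ve)$ equals $2(n+1)(n+2)/\alpha$.
\end{Theorem}
\begin{proof}
For small $r$ we have $\ph(c)-1\le\op\le\ph(c)$. In the linear case we also have $\|\bar B(\ox-c)\|\le r$. Thus (H1) holds.

For $x\ne\ox$ near $\ox$, let $\omega(x)$ be the left-hand side of \eqref{ES} divided by $\ph(x)-\op$. All apexes tend to $\ox$ as $r\downarrow0$. To get (H2), it therefore suffices to show that $\omega(x)\le\theta(\ph(x)-\op)$ for $x\ne\ox$ near $\ox$. In case (i) this holds since $\omega(x)\to0$. In case (iii) it holds since $\omega(x)=O((\ph(x)-\op)^{\alpha_0})$.

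In case (ii), fix a small closed ball $U$ around $\ox$ on which $\ox$ is the only minimizer, and define
$$\theta(s):=\min\Big\{\frac1{8D},\;s+\sup\big\{\omega(x)\;\big|\;x\in U,\;0<\ph(x)-\op\le s\big\}\Big\},$$
where $\sup\emptyset:=0$. This is a tolerance with $\theta(0+)=0$, and it dominates $\omega$ as required.

By Lemma~\ref{well}, the algorithm never fails, and at most $K(\ve)$ iterates have a gap larger than $\ve$. Counting the call at $c$, we get $N(\ve)\le K(\ve)+2$. All the rates now follow from Lemma~\ref{count}.
\end{proof}

\begin{Remark}[\bf comparison with other methods]
Assumptions (H1) and (H2) take the place of the solvability, metric regularity and semismooth$^*$ assumptions of \cite{KMP}. In particular, the constraint $B\succeq\lambda I$ in \eqref{sdp} makes the Newton equation $B(x-c)=b$ uniquely and stably solvable.

With $B=I$ and the one-sided constraints $m(x^i,v^i)\ge\ph(x^i)$, Step~1 would be Kelley's method. The gain in speed comes from the two-sided constraints. Each of them reduces the volume in Lemma~\ref{count} by the factor $4D\theta$, which tends to zero together with the gap.

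By Proposition~\ref{rel}(i), Theorem~\ref{local} applies at isolated sharp semismooth minimizers without the optimal value required in \cite{CD}. By Proposition~\ref{rel}(ii), it applies at the tilt-stable minimizers of ${\cal C}^{1,1}$ functions in \cite{KMP} without any generalized Hessian.
\end{Remark}

\section{Globalization for Convex Functions}\label{glob}

Theorem~\ref{local} needs a good center, radius and tolerance. For convex functions these can be found automatically. A wrong choice either causes no harm or is eventually exposed by a function value below the current level.

Fix a sequence $(j_\nu,r_\nu)$ in which every pair $(j,1/i)$ with $i,j\in\mathbb N$ occurs infinitely often. For a model class of dimension $D$ and $T\in[1,\infty]$, define the tolerance
\begin{equation}\label{tol}
\theta_{j,T}(s):=\min\Big\{\frac1{8D},\;\max\Big\{s^{1/j},\frac{2^{-TD}}{4D}\Big\}\Big\},\qquad2^{-\infty}:=0.
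\end{equation}

\begin{Algorithm}[\bf globalized black-box Newton-type algorithm]\label{galg}
Fix $T\in[1,\infty]$.\\[1ex]
{\bf Step~0:} Call the oracle at a starting point $z^1$. Set $i:=1$ and $\nu:=1$.\\[0.5ex]
{\bf Step~1:} Let $c$ be a best point evaluated so far. Start a new run of Algorithm~\ref{alg} with the class $\mathcal P(c,r_\nu,j_\nu)$ and the tolerance $\theta_{j_\nu,T}$.\\[0.5ex]
{\bf Step~2:} With the subgradient $v$ obtained at $z^i$, put $z^{i+1}:=z^i-v/(i\|v\|)$, or $z^{i+1}:=z^i$ if $v=0$. Call the oracle at $z^{i+1}$ and increase $i$ by one.\\[0.5ex]
{\bf Step~3:} Make one iteration of the current run. If it fails, or if its level $\ell_k$ exceeds the smallest function value observed so far, increase $\nu$ by one and return to Step~1. Otherwise return to Step~2.
\end{Algorithm}

The {\em linear variant} of Algorithm~\ref{galg} uses the classes $\mathcal A(c,r_\nu,1/j_\nu)$, so all its subproblems are semidefinite programs.

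\begin{Theorem}[\bf global convergence]\label{global}
Let $\ph\colon\R^n\to\R$ be convex and Euler semismooth at its minimizer $\ox$. Then, for every starting point, Algorithm~{\rm\ref{galg}} starts only finitely many runs and satisfies the following:\\[0.5ex]
{\bf(i)} If $T<\infty$, then $\limsup_{\ve\downarrow0}N(\ve)/\log_2(1/\ve)\le2/T$.\\[0.5ex]
{\bf(ii)} If $T=\infty$ and the Euler semismoothness is of positive order, then $N(\ve)=O(\log\log(1/\ve))$.\\[0.5ex]
The same holds for the linear variant if $\ph$ is linearly Euler semismooth at $\ox$.
\end{Theorem}
\begin{proof}
We work in case (i) or (ii). The minimizer is unique, so the sublevel sets of $\ph$ are bounded. Step~2 is the normalized subgradient method with steps $1/i$, and therefore $\ph(z^i)\to\op$; see \cite[Theorem~2.2]{Shor}. Hence the smallest observed value tends to $\op$, and the best points tend to $\ox$.

Choose $j$ so large that it bounds the degrees and coefficients of $\bar w$. For the linear variant, require instead that $j^{-1}I\preceq\bar B$. In case (ii), require also that $1/j$ be smaller than the order of $\bar w$. By Theorem~\ref{local}, there is $r\in\{1,\frac12,\frac13,\dots\}$ such that every run with the parameters $(j,r)$ and with $\|c-\ox\|\le r$ satisfies (H1) and (H2). By Lemma~\ref{well}, such a run never fails and has $\ell_k\le\op$, so it is never interrupted. If infinitely many runs were started, one of them would be of this kind, which is a contradiction.

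The last run need not satisfy (H1) or (H2), but it never fails. Its levels are nondecreasing and never exceed the smallest observed value, which tends to $\op$. Thus $\ell_k\le\op$, and so $\ph(x^k)-\op\le s_k$ for all $k$. Each iteration of this run costs two calls. Consequently $N(\ve)\le C+2K(\ve)$, where $C$ is a constant and $K$ refers to the last run.

If $T<\infty$, then \eqref{tol} gives $4D\theta(0+)=2^{-TD}$, and (i) follows from Lemma~\ref{count}(i). Assertion (ii) follows from Lemma~\ref{count}(ii).
\end{proof}

\begin{Corollary}[\bf an algorithm without parameters]\label{universal}
There is a deterministic black-box algorithm, whose only input is a starting point, with the following property. For every convex $\ph\colon\R^n\to\R$ that is Euler semismooth at its minimizer, it satisfies $N(\ve)=o(\log(1/\ve))$. If the order is positive, it satisfies $N(\ve)=O(\log\log(1/\ve))$.
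\end{Corollary}
\begin{proof}
Run independent copies of Algorithm~\ref{galg} numbered $q=0,1,2,\dots$. Copy $0$ uses $T=\infty$, and copy $q\ge1$ uses $T=4^q$. Give the oracle calls numbered $2^q(2i-1)$, $i\in\mathbb N$, to copy $q$. If $N_q$ counts the calls of that copy, then $N\le2^{q+1}N_q$ for every $q$. Theorem~\ref{global}(i) gives
$$\limsup_{\ve\downarrow0}\frac{N(\ve)}{\log_2(1/\ve)}\le2^{2-q}\quad\mbox{for all }\;q\ge1,$$
which proves the first claim. The second one follows from Theorem~\ref{global}(ii) applied to copy $0$.
\end{proof}

\section{Applications to Partly Smooth, Definable and Composite Functions}\label{appl}

We now verify Euler semismoothness, beginning with the $\mathcal{VU}$ setting. We write $P_U$ for the orthogonal projector onto a subspace $U$.

\begin{Theorem}[\bf partly smooth functions]\label{VU}
Let $\ph$ be weakly convex around $\ox$ and partly smooth at $\ox$ relative to $M$. Assume that, for some $\kappa>0$,
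\begin{equation}\label{nondeg}
0\in{\rm ri}\,\partial\ph(\ox)\qquad\mbox{and}\qquad\ph(x)\ge\op+\kappa\|x-\ox\|^2\;\mbox{ for all }\;x\in M\mbox{ near }\ox.
\end{equation}
Let $U$ be the tangent space of $M$ at $\ox$, and let $V:=U^\perp$. Then $\ph$ is linearly Euler semismooth at $\ox$ with $\bar B=\frac12P_U+P_V$. The order is positive if $\ph$ is definable near $\ox$ in a polynomially bounded structure.
\end{Theorem}
\begin{proof}
Near $\ox$ the manifold $M$ is parameterized by $p(u):=\ox+u+\psi(u)$, where $\psi\colon U\to V$ is ${\cal C}^2$-smooth and $\psi(u)=Q(u)+o(\|u\|^2)$ with a quadratic mapping $Q$. By Definition~\ref{ps}(i) and \eqref{nondeg},
$$\ph(p(u))-\op=q(u)+o(\|u\|^2)$$
with a positive-definite quadratic form $q$ on $U$.

Let $\chi$ be the support function of $\partial\ph(\ox)$. We claim that
\begin{equation}\label{first}
\ph(p+h)-\ph(p)=\chi(h)+o(\|h\|)\quad\mbox{as }\;p\to\ox\mbox{ in }M\mbox{ and }h\to0.
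\end{equation}
Indeed, \eqref{wc} gives
$$\max_{v\in\partial\ph(p)}\la v,h\ra-\tfrac\rho2\|h\|^2\le\ph(p+h)-\ph(p)\le\max_{v\in\partial\ph(p+h)}\la v,h\ra+\tfrac\rho2\|h\|^2.$$
By Definition~\ref{ps}(iii) and local boundedness, $\partial\ph(p)\to\partial\ph(\ox)$ in the Hausdorff distance. So the left-hand side is $\chi(h)+o(\|h\|)$. By outer semicontinuity, the right-hand side is at most $\chi(h)+o(\|h\|)$. This proves \eqref{first}.

Put $B:=\frac12P_U+P_V$. For $u\in U$ and $z\in V$ we have
$$\ox+t^B(u+z)=p(\sqrt t\,u)+t\big(z-t^{-1}\psi(\sqrt t\,u)\big),$$
and $t^{-1}\psi(\sqrt t\,u)\to Q(u)$ uniformly for bounded $u$. Hence \eqref{first} shows that the functions \eqref{blow} converge, uniformly on bounded sets, to
$$\ph_0(u+z)=q(u)+\chi\big(z-Q(u)\big).$$
By Definition~\ref{ps}(ii) and \eqref{nondeg}, the set $\partial\ph(\ox)$ contains a neighborhood of the origin in $V$. So $\chi$ is positive on $V\setminus\{0\}$, and $\ph_0$ is positive off the origin. Both assertions now follow from Theorem~\ref{scaling}.
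\end{proof}

This answers the question posed in Section~\ref{intro-ref}.

\begin{Corollary}[\bf black-box superlinear convergence in the $\mathcal{VU}$ setting]\label{answer}
There is a deterministic black-box algorithm, whose only input is a starting point, that achieves \eqref{goal} for every convex $\ph\colon\R^n\to\R$ that is partly smooth at its minimizer and satisfies \eqref{nondeg}. It makes one call per subgradient step or semidefinite program. If $\ph$ is subanalytic near the minimizer, then $N(\ve)=O(\log\log(1/\ve))$. For weakly convex functions, these rates are attained locally by Algorithm~{\rm\ref{alg}} with the class $\mathcal A(c,r,\frac12)$ and the tolerances of Theorem~{\rm\ref{local}}.
\end{Corollary}
\begin{proof}
Combine Theorem~\ref{VU} with Theorem~\ref{local} and with Corollary~\ref{universal}, using the linear variant in the latter.
\end{proof}

The next theorem makes no reference to a manifold. Part (i) reflects the known genericity of $\mathcal{VU}$ structure \cite{BDL,DIL}; we include a short direct proof. The weights in part (ii) are constructed as Schulz \cite{Schulz} did for smooth convex functions of finite type.

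\begin{Theorem}[\bf definable convex functions]\label{tame}
Let $f\colon\R^n\to\R$ be convex and definable in an o-minimal structure.\\[0.5ex]
{\bf(i)} For almost every $p\in\R^n$, the function $\ph:=f-\la p,\cdot\ra$ either has no minimizer, or has a unique one at which it is linearly Euler semismooth. The order is positive if the structure is polynomially bounded.\\[0.5ex]
{\bf(ii)} Let the structure be polynomially bounded, and let $\ph:=f$ have a unique minimizer $\ox$. For $u\ne0$, let $\mu(u)$ be the exponent in {\rm(O3)} of the function $s\mapsto\ph(\ox+su)-\op$. If $\mu(u)=\mu(-u)$ for all $u\ne0$, then $\ph$ is linearly Euler semismooth of positive order at $\ox$.
\end{Theorem}
\begin{proof}
We use the following observation in both parts. Suppose that the convex functions \eqref{blow} are definable in $(t,y)$, and that $\ph_t(y)$ is bounded as $t\downarrow0$ for each $y$. Then they converge pointwise by (O1), and hence uniformly on bounded sets by \cite[Theorem~10.8]{Rock}. To apply Theorem~\ref{scaling}, it is then enough to check that the limit $\ph_0$ is positive off the origin.

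(i) There is no minimizer if $p$ lies outside the domain of the conjugate function $f^*$. By (O2), almost every other $p$ has a neighborhood on which $f^*$ is ${\cal C}^3$-smooth and $\nabla^2f^*$ has constant rank. Fix such a $p$. The unique minimizer of $\ph$ is $\ox=\nabla f^*(p)$. Put $A:=\nabla^2f^*(p)$, $U:={\rm rge}\,A$ and $V:=\ker A$.

Near $p$, the convex set $\partial f(\ox)$ is the fiber of $\nabla f^*$ over $\ox$. By the constant rank theorem it is there a manifold with tangent space $V$ at $p$. A convex set lies in the translate of its tangent cone, so $\partial f(\ox)$ lies in $p+V$ and contains a neighborhood of $p$ in $p+V$. This gives $\ph(x)-\op\ge c\|P_V(x-\ox)\|$ for some $c>0$.

Next, $f^*(p+\xi)\le f^*(p)+\la\ox,\xi\ra+C\|\xi\|^2$ for small $\xi$ and some $C>0$. By Fenchel's inequality, $\ph(x)-\op\ge\la\xi,x-\ox\ra-C\|\xi\|^2$. Taking $\xi=(x-\ox)/(2C)$ yields $\ph(x)-\op\ge\|x-\ox\|^2/(4C)$ near $\ox$.

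Finally, for small $u\in U$ let $\xi\in U$ solve $A\xi=u$, and put $x_u:=\nabla f^*(p+\xi)$. Then $x_u=\ox+u+O(\|u\|^2)$ and $\xi\in\partial\ph(x_u)$. Hence $\ph(x_u)-\op\le\la\xi,x_u-\ox\ra=O(\|u\|^2)$.

Using the Lipschitz continuity of $\ph$, we conclude that there are $c',C'>0$ with
$$c'\big(\|u\|^2+\|z\|\big)\le\ph(\ox+u+z)-\op\le C'\big(\|u\|^2+\|z\|\big)$$
for all small $u\in U$ and $z\in V$. For $B=\frac12P_U+P_V$, the same bounds hold for $\ph_t(u+z)$ when $t$ is small. So the initial observation applies.

(ii) Convexity gives $\mu(u)\ge1$. With the convention $\mu(0):=\infty$, it also gives $\mu(u+u')\ge\min\{\mu(u),\mu(u')\}$. By assumption, $\mu$ is invariant under multiplication by nonzero scalars. Thus the sets $\{u\mid\mu(u)\ge\beta\}$ are subspaces, and $\mu$ takes finitely many finite values $\mu_1<\dots<\mu_d$.

Put $S_i:=\{u\mid\mu(u)\ge\mu_i\}$ and $S_{d+1}:=\{0\}$. Let $E_i$ be the orthogonal complement of $S_{i+1}$ in $S_i$, and let $B:=\sum_i\mu_i^{-1}P_{E_i}$. The mapping $t\mapsto t^B$ is definable by (O3). Each nonzero $u\in E_i$ has $\mu(u)=\mu_i$, so $\ph_t(u)$ tends to a finite positive limit. For $y=y_1+\dots+y_d$ with $y_i\in E_i$, convexity gives
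$$0\le\ph_t(y)\le\frac1d\sum_{i=1}^d\ph_t(d\,y_i).$$
Hence the limit $\ph_0$ exists. It is convex and nonnegative, vanishes at the origin, and satisfies \eqref{hom}.

Suppose that $\ph_0(y)=0$ for some $y\ne0$, and let $i$ be the first index with $y_i\ne0$. By \eqref{hom} and convexity, $\ph_0(s^{-1/\mu_i}s^By)=0$ for all $s\ge1$. These points converge to $y_i$ as $s\to\infty$, which contradicts $\ph_0(y_i)>0$.
\end{proof}

Part (ii) covers, for instance, every real-analytic convex function with a unique minimizer, however degenerate its Hessian is. Part (i) covers almost all linear perturbations of the largest eigenvalue of an affine family of symmetric matrices.

Polynomial models allow us to drop the condition $0\in{\rm ri}\,\partial\ph(\ox)$ for the decomposable functions of Shapiro \cite{Shapiro}.

\begin{Theorem}[\bf composite functions without strict complementarity]\label{composite}
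Let $d\in\mathbb N$, and suppose that near $\ox$
$$\ph(x)=\op+\max_{y\in Y}\la y,F(x)\ra,$$
where $Y\subset\R^l$ is nonempty, compact and convex, and $F\colon\R^n\to\R^l$ is ${\cal C}^{d+2}$-smooth with $F(\ox)=0$. Assume that $\nabla F(\ox)^*$ is injective on ${\rm span}(Y-Y)$, and that $\ph(x)-\op\ge\kappa\|x-\ox\|^d$ near $\ox$ for some $\kappa>0$. Then $\ph$ is Euler semismooth of order $1/d$ at $\ox$.
\end{Theorem}
\begin{proof}
Fix $y_0\in Y$ and a matrix $E$ whose columns form a basis of ${\rm span}(Y-Y)$. Near $\ox$ the matrix $J(x):=\nabla F(x)^*E$ is injective, and its left inverse $J^+:=(J^*J)^{-1}J^*$ is ${\cal C}^{d+1}$-smooth. If $Y$ is a singleton, the terms involving $E$ below are absent.

By the chain rule, each $v\in\partial\ph(x)$ equals $\nabla F(x)^*y$ for some $y\in Y$ with $\la y,F(x)\ra=\ph(x)-\op$. Write $y=y_0+E\xi$. Then $\xi=J^+(x)(v-\nabla F(x)^*y_0)$, and we obtain the exact identity
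$$\ph(x)=\op+\tilde\pi(x)+\la v,\tilde Z(x)\ra,$$
where
$$\tilde Z(x):=J^+(x)^*E^*F(x),\qquad\tilde\pi(x):=\la y_0,F(x)\ra-\la\nabla F(x)^*y_0,\tilde Z(x)\ra.$$
Both mappings are ${\cal C}^{d+1}$-smooth and vanish at $\ox$. Replace them by their Taylor polynomials of degree $d$ at $\ox$. This gives a Newton model with apex $\ox$ and level $\op$. Since the subgradients are locally bounded, its error is $O(\|x-\ox\|^{d+1})=O((\ph(x)-\op)^{1+1/d})$.
\end{proof}

\begin{Example}[\bf the Lasso problem]
Let $\ph(x):=\frac12\|Ax-b\|_2^2+\gamma\|x\|_1$ with $\gamma>0$ have a unique minimizer $\ox$, and put $I_0:=\{i\mid\ox_i=0\}$. The function $\ph(x)-\gamma\sum_{i\in I_0}|x_i|-\op$ is a quadratic $F_0(x)$ near $\ox$. So $\ph$ has the form required in Theorem~\ref{composite} with
$$F(x):=\big(F_0(x),(x_i)_{i\in I_0}\big),\qquad Y:=\{1\}\times[-\gamma,\gamma]^{I_0},$$
and the injectivity condition holds.

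For small $h$ we have $\ph(\ox+h)-\op=\ph'(\ox;h)+\frac12\|Ah\|_2^2$, where both terms are nonnegative. By uniqueness of the minimizer, their sum is positive on the unit sphere. This gives quadratic growth. Hence the algorithm of Corollary~\ref{universal} has $N(\ve)=O(\log\log(1/\ve))$, with or without strict complementarity and without being given $A$, $b$ or $\gamma$.
\end{Example}

\section{Concluding Remarks}\label{conc}

We have shown that function values and single subgradients suffice for superlinear convergence in the $\mathcal{VU}$ setting, with all oracle calls counted. The Newton step comes from an Euler identity whose weights are fitted together with the minimizer and the optimal value. In Theorems~\ref{VU}--\ref{composite}, the objective gap dominates a power of the distance to $\ox$, so the best iterates also converge R-superlinearly.

The results are asymptotic and concern oracle calls in exact arithmetic. The additive constants and the size of the region of local convergence depend on the function, and we make no claim about numerical performance. Example~\ref{scope} shows that the analysis does not cover every semialgebraic convex function. It remains open whether the method can be extended to all subanalytic convex functions, whether the factor $n^2$ in Theorem~\ref{local}(iii) can be reduced, and whether the semidefinite subproblems can be replaced by low-rank updates.

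\makeatletter
\immediate\write\@auxout{\string\newlabel{intro-ref}{{1}{1}}}
\makeatother
\end{document}
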